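\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{rem}{Remark}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\M}{\mathcal M}
\newcommand{\R}{\mathcal R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Sg}{\mathfrak S}
\newcommand{\fw}{\mathfrak w}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\ff}{\mathfrak f}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bk}{\mathbf k}
\newcommand{\lap}{\lessapprox}
\newcommand{\gap}{\gtrapprox}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\modd}[1]{\;(\textup{mod}\;#1)}

\begin{document}
\title{Prime values of $a^2+f(b)^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be an integer polynomial of degree between $2$ and $8$ with no repeated root. We show that $a^2+f(b)^2$ is prime infinitely often, even with $b$ prime, and we prove the Bateman--Horn asymptotic formula when $f$ is quadratic or cubic. One step is a uniform bound for the number of integral friezes with given sides, which we deduce from Vojta's height inequality, whose proof was recently announced.
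\end{abstract}
\maketitle

\section{Introduction}

An irreducible polynomial with no local obstruction is expected to take infinitely many prime values. Few cases are known in which the values are sparse. Following Heath-Brown and Li \cite{HBL}, say that a sequence has exponential density $\lambda$ if it has $X^{\lambda+o(1)}$ terms up to $X$.

Friedlander and Iwaniec \cite{FI} treated $a^2+b^4$, of density $3/4$, and Heath-Brown \cite{HB} treated $a^3+2b^3$, of density $2/3$. Heath-Brown and Li \cite{HBL} showed that $b$ may be taken prime in the first of these. Maynard \cite{May} handled incomplete norm forms of density at least $15/22$, and Li \cite{Li} reached any density above $43/67=0.641\ldots$ by making $b$ small in $a^3+2b^3$. For $a^2+b^2$ with $b$ in a general set $\B\subset[1,Y]$, Fouvry and Iwaniec \cite{FouI} require $\#\B\gg Y(\log Y)^{-A}$, and Merikoski \cite{Mer2} requires $\#\B\gg Y^{1-\delta}$ for a small $\delta>0$. Merikoski \cite{Mer1} also proved a lower bound for primes $a^2+(b^2+1)^2$. In this paper we treat $a^2+f(b)^2$ for general $f$, down to density $9/16$.

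\begin{thm}\label{T1}
Let $f\in\Z[y]$ have degree $k\ge2$ and no repeated root. Let $\vartheta_p$ be the proportion of residue classes modulo $p$ which are roots of $f$, let $\chi_4$ be the non-principal character modulo $4$, and put
\[\Sg_f=\prod_p\Big(1-\frac{\chi_4(p)}{p-1}(1-\vartheta_p)\Big)>0.\]
If $k\le3$ then
\[\#\{1\le a\le Z^k,\ 1\le y\le Z:\ a^2+f(y)^2\text{ is prime}\}\sim\Sg_f\frac{Z^{k+1}}{2k\log Z}.\]
If $k\le8$ the left side is at least $1/20$ of the right side for all large $Z$. Both statements hold with $y$ restricted to primes, if $\vartheta_p$ is the proportion among reduced classes and the right side is divided by $\log Z$.
\end{thm}

For example, we obtain asymptotic formulae for primes $a^2+(b^3+1)^2$ and $a^2+(p^3+1)^2$, and there are infinitely many primes $a^2+(p^8+1)^2$. The proof makes little use of the polynomial $f$. Write
\[\Sg(b)=\prod_{p\nmid b}\Big(1-\frac{\chi_4(p)}{p-1}\Big).\]

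\begin{thm}\label{T2}
Fix $C\ge2$. For each large $Y$ let $\B\subset[Y/C,CY]$ be a set of $B$ integers, and let $\B^{\delta}$ consist of its elements having a prime factor in $[Y^{\delta^2},Y^\delta]$. Suppose that
\begin{equation}\label{H1}
\#\{b\in\B: d\mid b\}\le\frac{B(\tau(d)\log Y)^C}{\min(d,Y^{1/C})}\qquad(d\ge1)
\end{equation}
and
\begin{equation}\label{H2}
\lim_{\delta\to0}\ \liminf_{Y\to\infty}\ \sum_{b\in\B^\delta}\Sg(b)\Big/\sum_{b\in\B}\Sg(b)=1.
\end{equation}
If $B\ge Y^{1/3-o(1)}$ then
\[\#\{1\le a\le Y,\ b\in\B:\ a^2+b^2\text{ is prime}\}\sim\frac{Y}{2\log Y}\sum_{b\in\B}\Sg(b).\]
If $B\ge Y^{1/8-o(1)}$ the left side is at least $1/18$ of the right side for all large $Y$.
\end{thm}

\begin{rem}
Our theorems depend on Vojta's height inequality \cite{Voj}, a proof of which has just been announced in the preprint \cite{OAI}. We have not checked that proof. The inequality is stated in Section \ref{S8} and is used only there.
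\end{rem}

\begin{rem}
Condition \eqref{H2} says that elements of $\B$, like typical integers, have fairly small prime factors. Primes fail \eqref{H2} and perfect powers fail \eqref{H1}, so we prove nothing about $a^2+b^6$ or $a^2+p^6$.
\end{rem}

The difficulty lies in the bilinear sums. After factoring $a+bi=\bar wz$ these become $\sum\alpha(w)\beta(z)$, taken over vectors with $\det(w,z)\in\B$. When $|z|^2\asymp N\le Y$, one application of Cauchy's inequality and a lattice point count can reach only $Y/B<N<B^2$. This range is empty for $B\le Y^{1/3}$. We obtain essentially the whole range $Y/B<N<Y$.

To do so we regard the condition $\det(w,z)\in\B$ as defining a graph, and play a count of cycles against a lower bound for multiplicities. This strategy is due to Sarnak and Xue \cite{SX}. The edges whose determinant is divisible by a small prime $p$ form about $p$ disjoint copies of a single graph, one in each lattice of index $p$. That graph has few cycles, and hence only $Y^{o(1)}$ large eigenvalues. If the bilinear sum is large, the restrictions of $\beta$ to the different lattices must therefore resemble one another. We rule this out by combining several primes $p$ and applying the equidistribution theorem of \cite{HBL}.

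The count of cycles may be of interest in itself. By a \emph{frieze} of order $n$ we mean a skew-symmetric array $(\Delta_{ij})$, indexed by $i,j\in\Z/n\Z$, with $\Delta_{ij}\ne0$ for $i\ne j$ and
\[\Delta_{ik}\Delta_{jl}=\Delta_{ij}\Delta_{kl}+\Delta_{il}\Delta_{jk}.\]
Its \emph{sides} are the $\Delta_{i,i+1}$. These are the non-zero frieze patterns with coefficients studied in \cite{CHJ}. The determinants of $n$ pairwise independent plane vectors form a frieze.

\begin{thm}\label{T3}
The number of friezes of order $n$ with given sides, and with integer entries of modulus at most $H$, is $O_{n,\epsilon}(H^\epsilon)$, uniformly in the sides.
\end{thm}

Throughout we put $X=Y^2$ and
\[\A=\{a+bi:1\le a\le Y,\ b\in\B,\ (a,b)=1\},\qquad \M=Y\sum_{b\in\B}\Sg(b)\gg\frac{YB}{\log X}.\]
We write $U\lap V$ for $|U|\le X^{o(1)}V$. In the two cases of Theorem \ref{T2} we take $\theta=1/3$ and $\theta=7/16$ respectively, so that $YB\gap X^{1-\theta}$. We identify $\Z[i]$ with $\Z^2$, and use lower case Gothic letters for its ideals. An element or ideal is \emph{primitive} if no rational prime divides it, and is \emph{$y$-rough} if all its prime factors have norm at least $y$. Implied constants may depend on fixed parameters such as $C$, $\eta$ and $\delta$, unless stated otherwise.

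\section{Setting up the sieve}

We first deduce Theorem \ref{T1} from Theorem \ref{T2}. Take $Y=Z^k$ and $\B=\{|f(y)|:\epsilon Z<y\le Z\}$, where $y$ runs over integers or over primes. Since $f$ has $O_f(k^{\omega(d)})$ roots modulo $d$, condition \eqref{H1} holds. For $j=1,2$ we can write $\Sg(b)^j=\sum_{d\mid b}h_j(d)$ with $h_j(d)\ll d^{-1+o(1)}$. Truncate this at $d\le Z^{1/2}$, and use the Siegel--Walfisz and Brun--Titchmarsh theorems if $y$ is prime. We find that $\Sg(b)$ has mean $\Sg_f+o(1)$ and bounded mean square on $\B$. An upper bound sieve and the prime ideal theorem give $\#(\B\setminus\B^\delta)\ll\delta B$ for large $Y$, with a constant independent of $\delta$. So \eqref{H2} follows from Cauchy's inequality. Finally, an upper bound sieve in $a$ shows that the values $y\le\epsilon Z$ contribute a proportion $O(\epsilon)$ of the main term.

Theorem \ref{T2} rests on three propositions. The first gives the level of distribution.

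\begin{prop}\label{P1}
For $\eta>0$ there is $c>0$ with the following property. Let $\B'\subset\B$, let $I\subset(0,Y]$ be an interval, and fix a class $a_0\modd h$. Let $E(\fw,b)$ be the set of integers $a\equiv a_0\modd h$ with $(a,b)=1$ and $\fw\mid a+bi$, and let $\varrho(\fw,b)$ be its natural density. Then
\[\sum_{N\fw\le X^{1-\theta-\eta}}\Big|\sum_{b\in\B'}\big(\#(E(\fw,b)\cap I)-\varrho(\fw,b)|I|\big)\Big|\ll h^{O(1)}YBX^{-c}.\]
\end{prop}

\begin{prop}\label{P2}
Let $0<\eta\le1/100$, and let $\lambda$ be bounded and supported on $X^\eta$-rough ideals of norm at most $X^{0.53}$. Then
\[\frac{\log X}{\M}\sum_{\substack{n\in\A\\ X^\eta\textup{-rough}}}\ \sum_{\fw\mid n}\lambda(\fw)=\frac{e^{-\gamma_0}}{\eta}\sum_{\fw}\frac{\lambda(\fw)+O(e^{-1/(40\eta)}|\lambda(\fw)|)}{N\fw}+o(1),\]
where $\gamma_0$ is Euler's constant and the implied constant is absolute. The same holds if $\A$ is replaced by the set of ideals with norm in $(X,2X]$, and $\M$ by $X$.
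\end{prop}

\begin{prop}\label{P3}
Let $\eta>0$, and let $\alpha,\lambda$ be bounded and supported on $X^\eta$-rough ideals. Suppose that $X^{1/2+\eta}\le N\fw\le X^{1-\theta-\eta}$ and $N(\fw\fm)\le X^{1-\eta}$ whenever $\alpha(\fw)\lambda(\fm)\ne0$. Then, with $\fp$ running over prime ideals,
\[\sum_{n\in\A}\ \sum_{(n)=\fw\fm\fp}\alpha(\fw)\lambda(\fm)\log N\fp=\M\Big(\sum_{\fw,\fm}\frac{\alpha(\fw)\lambda(\fm)}{N(\fw\fm)}+o(1)\Big).\]
\end{prop}

We combine these using Harman's sieve \cite{Har}, in the non-iterative form introduced by Ford and Maynard \cite{FM}. If $(n)=\fp_1\cdots\fp_r$, the \emph{pattern} $\bu(n)$ is the multiset of numbers $u_i=\log N\fp_i/\log Nn$, which we call its parts. We write $|\bv|$ for the sum of a multiset $\bv$. Call a function $F$ of patterns \emph{simple} if it is bounded, vanishes whenever some part is sufficiently small, and is locally constant except where some subsum lies in a fixed finite subset of $(0,1)$. Put
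\[\av F_Y=\frac{\log X}{\M}\sum_{n\in\A}F(\bu(n)),\qquad \av F=\sum_{r\ge1}\frac1{r!}\int_{u_1+\dots+u_r=1}F(\bu)\frac{du_1\cdots du_{r-1}}{u_1\cdots u_r}.\]
By the prime ideal theorem, $\av F$ is the limit of the analogue of $\av F_Y$ for the ideals with norm in $(X,2X]$.

Proposition \ref{P2} shows that the patterns with all parts at least $\eta$, and a subsum within $\epsilon$ of a given $s\in(0,1/2]$, have $\av\cdot_Y$-mass $O_\eta(\epsilon)+o(1)$. Taking complements gives the same for $s\in(1/2,1)$. So the discontinuities of a simple function can be ignored, as can the difference between $\log Nn$ and $\log X$.

\begin{lem}\label{L1}
If $F$ is simple and supported on patterns with a subsum in $[\theta,1-\theta]$, then $\av F_Y\to\av F$.
\end{lem}
\begin{proof}
We may discard patterns with a subsum close to $1/2$ or $1-\theta$. Each remaining pattern can be ordered so that $u_1+\dots+u_j\in[1/2+\eta,1-\theta-\eta]$ for some $j<r$, with $\eta>0$ fixed. Confine $(u_1,\dots,u_{r-1})$ to a small box, and apply Proposition \ref{P3} with $\fw=\fp_1\cdots\fp_j$ and $\fm=\fp_{j+1}\cdots\fp_{r-1}$. This gives the density $1/(u_1\cdots u_r)$ for ordered patterns.
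\end{proof}

Let $\R$ be the set of patterns with all parts greater than $1-2\theta$ and no subsum in $[\theta,1-\theta]$.

\begin{lem}\label{L2}
Let $g$ be a bounded function of multisets $\bv$, supported on $|\bv|<1/2$, and locally constant except where some subsum lies in a fixed finite set. Put $G(\bu)=\sum_{\bv\subset\bu}g(\bv)$. Then $\av{G1_\R}_Y\to\av{G1_\R}$.
\end{lem}
\begin{proof}
If $\bv$ has $j$ parts not exceeding $1-2\theta$, and $\bv'$ is the rest of $\bv$, put $\tilde g(\bv)=(-1)^jg(\bv')1_{|\bv|<1/2}$. Let $\tilde G(\bu)=\sum_{\bv\subset\bu}\tilde g(\bv)$ if all parts of $\bu$ are at least $\eta$, and $\tilde G(\bu)=0$ otherwise. The two assertions of Proposition \ref{P2} give
\[\av{\tilde G}_Y=\av{\tilde G}+O_g(\eta^{-2}e^{-1/(40\eta)})+o(1),\]
with a constant independent of $\eta$. Suppose that $\bu$ has no subsum in $[\theta,1-\theta]$, but has a part $u_i\le1-2\theta$. Adding or removing $u_i$ preserves the condition $|\bv|<1/2$, so $\tilde G(\bu)=0$. Hence Lemma \ref{L1} applies to $\tilde G-G1_\R$. Now let $\eta\to0$.
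\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
The primes are counted by $\av{1_{r=1}}_Y$. Let $G_0$ correspond to $g_0(\bv)=(-1)^{\#\bv}1_{|\bv|<1/2}$. If $\theta=1/3$, then $\R$ contains only the pattern with $r=1$, and Lemma \ref{L2} gives the asymptotic formula.

Now let $\theta=7/16$ and $\bu\in\R$, so that all parts exceed $1/8$ and $r\le7$. Call $\bv\subset\bu$ small if $|\bv|<7/16$. Of two complementary subsets exactly one is small, and a small subset has at most three elements. Let $J_3$ be the number of small triples, and $J_2$ the number of pairs with both parts in $(3/16,7/32)$. We have the following values.
\begin{itemize}
\item If $r$ is even then $G_0=0$, by taking complements.
\item If $r=3$ then $G_0=-2$ when all parts are below $7/16$, and $G_0=0$ otherwise.
\item If $r=5$ then $G_0=6-2J_3$. Here $J_3\le4$, since any two pairs which are not small must intersect. If $J_3=0$, then all pairs are small, so the second and third largest parts lie in $(3/16,7/32)$ and $J_2\ge1$.
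\item If $r=7$ then $J_3=35$ and $G_0=-20$.
\end{itemize}
Hence $G=G_0-6J_2-4J_3$ satisfies $1_{r=1}\ge G\ge1_{r=1}-2T-6J_2-5J_3$ on $\R$, where $T$ is the indicator of the patterns with three parts, all below $7/16$.

Since $1/(uvw)=1/(uv)+1/(vw)+1/(wu)$ when $u+v+w=1$, we have
\[2\av T=\iint_{\substack{u,v<7/16\\u+v>9/16}}\frac{du\,dv}{uv}\le\iint_{\substack{x,y>0\\x+y<5/7}}\frac{dx\,dy}{1-x-y}=\log\frac72-\frac57<0.5385.\]
The mass of the multisets with sum $s\ge1/4$ and all parts above $1/8$ is $8\omega(8s)\le4.56$, where $\omega$ now denotes Buchstab's function. Therefore
\[6\av{J_21_\R}\le6\cdot4.56\cdot\tfrac12\log^2\tfrac76<0.3251,\qquad 5\av{J_31_\R}\le5\cdot4.56\cdot\frac{8^3}{36\cdot16^3}<0.0792.\]
By Lemma \ref{L2}, $\liminf\av{1_{r=1}}_Y\ge\av{G1_\R}>0.057>1/18$.
\end{proof}

Propositions \ref{P1} and \ref{P2} are proved in the next two sections. Proposition \ref{P3} occupies Sections \ref{S5} to \ref{S7}, and Theorem \ref{T3} is proved in Section \ref{S8}.

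\section{Level of distribution}

We prove Proposition \ref{P1} by the method of Fouvry and Iwaniec \cite{FouI}, using their large sieve inequality
\begin{equation}\label{LS}
\sum_{D<d\le2D}\ \sum_{\nu^2\equiv-1\modd d}\Big|\sum_{n\le N}\gamma_ne(\nu n/d)\Big|^2\ll(D+N)\sum_n|\gamma_n|^2.
\end{equation}
Only primitive $\fw$ contribute. They correspond to pairs $(d,\nu)$ with $d=N\fw$, $0\le\nu<d$ and $d\mid\nu^2+1$, and then $\fw\mid a+bi$ means $a\equiv\nu b\modd d$.

Let $R$ be a small power of $X$. Replace $1_I$ by a smooth function $\Phi$ with $\Phi^{(j)}\ll(R/Y)^j$, which differs from it only within $Y/R$ of the endpoints. Detect $(a,b)=1$ by $\sum_{e\mid(a,b)}\mu(e)$ and discard the terms $e>R$. By the divisor bound, these steps cost $\lap YB/R$ in both the count and the main term. For each $e\le R$ we absorb the condition $e\mid b$ into $\B'$, and $e\mid a$ into the congruence modulo $h$, increasing $h$ by a factor at most $R$.

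Now fix $d,\nu,b$ modulo $h$, and take $D<d\le2D$. The congruences for $a$ are either inconsistent or equivalent to $a\equiv\nu b+dj\modd{dh'}$, where $h'=h/(h,d)$ and $j$ are fixed. By Poisson summation the error term for $(d,\nu,b)$ is
\[\sum_{l\ne0}e\Big(\frac{lj}{h'}\Big)e\Big(\frac{\nu lb}{dh'}\Big)\int\Phi(dh's)e(-ls)\,ds.\]
Here $s\ll Y/D$, and we may assume $|l|\le L=DhR^2/Y$. Fix $l$ modulo $h'$ and write $lb=n_0+h'n$ with $n_0$ fixed. Each $n$ arises $\lap1$ times. By Cauchy's inequality and \eqref{LS} the total is
\[\lap(hR)^{O(1)}\frac YD\,D^{1/2}\big((D+LY)LB\big)^{1/2}\ll(hR)^{O(1)}(YBD)^{1/2}.\]
Since $D\lap YBX^{-\eta}$, the proposition follows.

\section{Application of the Fundamental Lemma}

To prove Proposition \ref{P2} we sift the norms of the $n\in\A$ divisible by $\fw$ by the primes below $X^\eta$. We use upper and lower beta sieve weights of level $X^{1/40}$, the same for all $b$. If $d\mid Nn$ then exactly one ideal of norm $d$ divides $n$. As $0.53+1/40<9/16$, Proposition \ref{P1} bounds the sum of the remainders by $O(YBX^{-c})$.

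In the main terms, those $\fw$ which are imprimitive or not coprime to $b$ have $\sum1/N\fw\lap X^{-\eta/2}$ and are negligible. For the others, the Fundamental Lemma \cite[Lemma 6.8]{FIO} shows that each $b$ contributes
\[\big(1+O(e^{-1/(40\eta)})\big)\frac{Y\phi(b)}{b\,N\fw}\prod_{p<X^\eta,\ p\nmid b}\Big(1-\frac{1+\chi_4(p)}p\Big).\]
The product times $\phi(b)/b$ is asymptotic to $\Sg(b)e^{-\gamma_0}/(\eta\log X)$, uniformly in $b$. This proves the first assertion. The second follows in the same way, sifting by prime ideals, from the count $\pi x/4+O(x^{1/2})$ for ideals of norm up to $x$ and Mertens' theorem for $\Q(i)$.

\section{Reduction of Proposition \ref{P3} to a bilinear form bound}\label{S5}

Let $\Omega_N=\{z\in\mathbb C:N<|z|^2\le2N\}$. We call a function $\beta\lap1$ on $\Z^2$ \emph{$c$-uniform} if it is supported on primitive vectors in $\Omega_N$ and
\begin{equation}\label{unif}
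\sum_{z\in\mathcal C,\ z\equiv z_0\modd d}\beta(z)\ll N^{1-c}
\end{equation}
for all rectangles $\mathcal C$ with sides parallel to the axes, all integers $d\ge1$ and all $z_0$. This property survives restriction to a rectangle or a residue class. Our main estimate is the following.

\begin{prop}\label{P4}
Let $\eta,c>0$, and let $\delta>0$ be sufficiently small in terms of $\eta,c,C$. Then there is $c'>0$ such that the following holds. Let $X^{1/2+\eta}\ll M\ll X^{1-\theta-\eta}$ and $MN\asymp X$. Let $\alpha\lap1$ be supported on primitive vectors in $\Omega_M$, and let $\beta$ be $c$-uniform. Then
\[\sum_{\substack{\det(w,z)\in\B^\delta\\0<\operatorname{Re}\bar wz\le Y}}\alpha(w)\beta(z)\ll YBX^{-c'}.\]
\end{prop}

In this section we deduce Proposition \ref{P3}. By an upper bound sieve, each $b$ contributes $O_\eta(Y\Sg(b))$ to either side of it. By \eqref{H2} we may therefore replace $\B$ by $\B^\delta$ in the definitions of $\A$ and $\M$, with $\delta$ arbitrarily small. Choose a generator $\bar w$ for each $\fw$, and split into ranges $w\in\Omega_M$, $z\in\Omega_N$. We must evaluate
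\[S(\beta)=\sum_{\bar wz\in\A}\alpha(w)\beta(z),\qquad\beta(z)=1_{\Omega_N}(z)\sum_{(z)=\fm\fp}\lambda(\fm)\log N\fp.\]
The function $\beta$ need not be uniform, so we subtract an approximation built from Hecke characters. Merikoski \cite{Mer2} uses a similar device, and the factor $\Lambda_\ff$ below is a version of Heath-Brown's model for the primes \cite{HBG}.

\subsection{The approximation}
Let $Q$ be a power of $X$ with exponent sufficiently small in terms of $\eta$ and $C$. For $\bk\in\Z^2$ put $e_\bk(z)=(z/|z|)^{k_1}e(k_2\log_2|z|^2)$. These are the characters of the torus obtained by identifying the two boundary circles of $\Omega_N$. Let $\xi=\chi e_\bk$ run over the products in which $|\bk|=\max|k_i|\le Q$ and $\chi$ is a primitive character of $(\Z[i]/\ff)^*$ with $N\ff\le Q^2$. Define
\[\hat\beta(\xi)=\frac1{\pi\log2}\sum_z\frac{\beta(z)\bar\xi(z)}{|z|^2},\qquad \Lambda_\ff(z)=\frac{N\ff}{\phi(\ff)}\sum_{\substack{N\fq\le Q^2\\(\fq,\ff)=1}}\frac{\mu(\fq)}{\phi(\fq)}c_\fq(z),\]
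where $c_\fq$ is the Ramanujan sum of $\Z[i]$, and put
\[\beta^\sharp(z)=1_{\Omega_N}(z)\sum_\xi\hat\beta(\xi)\xi(z)\Lambda_\ff(z).\]
Expanding $c_\fq$ as a divisor sum shows that $\Lambda_\ff\lap1$ on $\Omega_N$.

\begin{lem}\label{L3}
We have $\sum_\xi|\hat\beta(\xi)|\ll(\log X)^{O(1)}$. If $N\ff,|\bk|\le(\log X)^A$, then for every $A'$,
\[\hat\beta(\xi)=1_{\xi=1}\frac4\pi\sum_\fm\frac{\lambda(\fm)}{N\fm}+O((\log X)^{-A'}).\]
\end{lem}
\begin{proof}
Fix $\fm$, so that $N\fp$ runs over $(U,2U]$ with $U\gg X^\eta$. The second claim follows from Mitsui's prime number theorem for sectors and residue classes \cite{Mit}. For the first, counting lattice points gives
\[\sum_{0<|z|^2\le V}\xi\bar\xi'(z)\ll\frac{V\,1_{\chi=\chi',\,k_1=k_1'}}{1+|k_2-k_2'|}+Q^{O(1)}V^{1/2}.\]
By duality, $\sum_\xi|\sum_{|z|^2\le V}a_z\xi(z)|^2\ll V\log X\sum|a_z|^2$ for $V\ge U^{1/4}$. Apply Vaughan's identity with both parameters equal to $U^{1/4}$. Estimate the linear sums by the first bound with $\xi'=1$. Estimate the bilinear sums by Perron's formula, Cauchy's inequality and the second bound. This gives $\sum_\xi|\sum_\fp\bar\xi(\fp)(\log N\fp)/N\fp|\ll(\log X)^{O(1)}$, where only characters with $\xi(i)=1$ need be considered. Now sum over $\fm$.
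\end{proof}

\begin{lem}\label{L4}
The restriction $\beta^\flat$ of $\beta-\beta^\sharp$ to primitive vectors is $c$-uniform, for some $c=c(\eta,C)>0$.
\end{lem}
\begin{proof}
By Lemma \ref{L3}, $\beta-\beta^\sharp\lap1$. So \eqref{unif} is trivial for $d>Q$, and we take $d\le Q$. In the mean of $\chi(z)\Lambda_\ff(z)1_{z\equiv z_0\modd d}$ over $\Z[i]$, only $\fq\mid d$ contribute. The mean vanishes unless $\ff\mid d$ and $(z_0,d)=1$, and it then equals $\chi(z_0)/\phi(d\Z[i])$. Since $\beta$ is supported on elements coprime to $d$, orthogonality of characters and a lattice point count give
\[\sum_{z\equiv z_0\modd d}(\beta-\beta^\sharp)(z)\,\bar e_\bk(z)|z|^{-2}\ll Q^{O(1)}N^{-1/2}\qquad(|\bk|\le Q).\]
Approximate $|z|^21_{\mathcal C}(z)$ on the torus by its Fej\'er mean of degree $Q$. The error is $O(NQ^{-1/2})$, except within $O(\sqrt{N/Q})$ of the boundary of $\mathcal C\cap\Omega_N$. Hence the sum of $\beta-\beta^\sharp$ in \eqref{unif} is $\lap NQ^{-1/2}$. Finally we impose primitivity by $\sum_{e\mid z}\mu(e)$, bounding the terms $e>Q^{1/4}$ trivially.
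\end{proof}

We have $S(\beta)=S(\beta^\sharp)+S(\beta^\flat)$. If $w,z$ are primitive and a rational prime $\ell$ divides $\bar wz$, then $\ell\mid Nw$, so $\ell\ge X^\eta$. Thus in $S(\beta^\flat)$ we may weaken the condition $(a,b)=1$ to the primitivity of $w$ and $z$, at a cost $\lap YBX^{-\eta}$. Proposition \ref{P4} then shows that $S(\beta^\flat)$ is negligible.

\subsection{The main term}
As $w$ is coprime to every $\ff$ and $\fq$, we have $\xi(z)\Lambda_\ff(z)=\bar\xi(\bar w)\xi(n)\Lambda_\ff(n)$ for $n=\bar wz$. Each function $\chi c_\fq$ has an integer period at most $Q^4$. Split $n$ into residue classes and into squares of side $YQ^{-A_0}$, with $A_0$ a large absolute constant, and apply Proposition \ref{P1}. That proposition also bounds the contribution of the squares meeting the boundary of $\bar w\Omega_N$. With a power saving, we obtain for $S(\beta^\sharp)$ the expression
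\begin{equation}\label{main}
\sum_\xi\hat\beta(\xi)\sum_w\frac{\alpha(w)\bar\xi(\bar w)}{|w|^2}\sum_{b\in\B^\delta}\sigma_\chi(b)\int_0^Ye_\bk(a+bi)1_{\bar w\Omega_N}(a+bi)\,da,
\end{equation}
where $\sigma_\chi(b)$ is the mean of $1_{(a,b)=1}\chi(a+bi)\Lambda_\ff(a+bi)$ over $a\in\Z$. The phase in the integral has derivative $(4\pi k_2a/\log2-k_1b)/(a^2+b^2)$. By the first and second derivative tests, the integral is $O(Y(1+|\bk|)^{-1/2})$.

Suppose first that $\chi=1$. If the sum over $\fq$ is completed, $\sigma_1(b)$ becomes an Euler product. The factor at $p\mid b$ is $(1-\chi_4(p)/p)^{-1}$. At $p\nmid b$ it is $1$, $1-(p-1)^{-2}$ or $1+(p^2-1)^{-1}$, according as $\chi_4(p)=0$, $1$ or $-1$. The product is $\frac\pi4\Sg(b)$, and by Rankin's trick the error in completing is $\lap Q^{-1/2}$.

For general $\chi$ let $h\ge(N\ff)^{1/2}$ be the least positive integer in $\ff$. By the same calculation, the primes not dividing $h$ contribute a factor $O(\log X)$. At primes dividing $h$ the condition $(a,b)=1$ is implied by $\chi(a+bi)\ne0$. So it remains to bound the mean $m(b)$ over $a$ of $\Theta(a+bi)$, where $\Theta=\chi c_\fq/\phi(\fq)$ and $\fq\mid h$ is square-free and coprime to $\ff$.

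By the evaluation of Gauss sums, the additive Fourier coefficients of $\Theta$ modulo $\ff\fq$ are $\ll h^{o(1)}N(\ff\fq)^{-1/2}$. Exactly $N(\ff\fq)/h$ additive characters are trivial on $\Z$. Parseval's identity therefore gives $\sum_{b\modd h}|m(b)|^2\ll h^{o(1)}$. Multiplying $a+bi$ by integers prime to $h$ shows that $|m(b)|$ depends only on $(b,h)$. Hence $m(b)\ll h^{o(1)}((b,h)/h)^{1/2}$, and \eqref{H1} yields
\[\sum_{b\in\B}|\sigma_\chi(b)|\ll B(\log X)^{O(1)}(N\ff)^{-1/6}.\]

By these bounds and Lemma \ref{L3}, the terms $\xi\ne1$ of \eqref{main} contribute $O(YB(\log X)^{-A})$ for every $A$. The term $\xi=1$, summed over $M$ and $N$, gives the main term of Proposition \ref{P3}.

\section{The bilinear form and the determinant graph}

Suppose that Proposition \ref{P4} is false. Then along some sequence $Y\to\infty$ its sum has modulus $\gap YB$. We work along this sequence. Below, $R$ denotes a quantity of size $X^{o(1)}$, chosen afresh at each use so that the terms discarded are less than half of the lower bound in hand.

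Split $w$ and $z$ into squares of sides $\sqrt M/R$ and $\sqrt N/R$. By the divisor bound, pairs of squares on which $0<\operatorname{Re}\bar wz\le Y$ holds only in part contribute $\lap YB/R$. So, after restricting $\alpha$ and $\beta$ to suitable squares, we may drop this condition.

Assign each $b\in\B^\delta$ to one of its prime factors $p\in[Y^{\delta^2},Y^\delta]$, and let $\B(p)$ be the set assigned to $p$. By \eqref{H1}, $\#\B(p)\lap B/p$, so that
\[S_p=\sum_{\det(w,z)\in\B(p)}\alpha(w)\beta(z)\lap YB/p.\]
Hence there are a number $P$ and a set $\mathcal P$ of $\gap P$ primes in $(P,2P]$ such that $|S_p|\gap YB/P$ for all $p\in\mathcal P$.

Primitive vectors $w,z$ with $p\mid\det(w,z)$ lie in a unique common lattice of index $p$. There are $O(P/R^2)$ such lattices containing a non-zero vector shorter than $\sqrt P/R$. Each contains $O(N/P)$ vectors $z$, and each $z$ has $\lap(B/P)\sqrt{M/N}$ partners $w$. These lattices contribute $\lap YB/(PR^2)$, and we discard them. Write each remaining lattice as $g\Z^2$ with $\det g=p$ and $\|g\|\lap\sqrt P$, and let $\mathcal G_p$ be the set of the chosen matrices $g$. Then
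\begin{equation}\label{copies}
\Big|\sum_{g\in\mathcal G_p}\sum_{u,v}K_p(v,u)\alpha(gv)\beta(gu)\Big|\gap YB/P.
\end{equation}
Here $u,v$ are primitive, with $|u|^2$ and $|v|^2$ within a factor $X^{o(1)}$ of $N/P$ and $M/P$, and $K_p(v,u)$ is the indicator of $p\det(v,u)\in\B(p)$. The essential point is that $K_p$ does not depend on $g$.

\begin{lem}\label{L5}
For some $r=r(\eta,C)$, the singular values of $K_p$ satisfy $\sum\sigma_i^{2r}\lap(B/P)^{2r}$.
\end{lem}
\begin{proof}
Take the bipartite graph defined by $K_p$, identify each vector with its negative, and let $A$ be the adjacency matrix of the resulting simple graph. It suffices to bound $t_r=\operatorname{tr}A^{2r}$, the number of closed walks of length $2r$.

Distinct vertices are independent vectors. So a walk with distinct vertices gives a frieze with sides $\pm b_i/p$, where $b_i\in\B(p)$. By Theorem \ref{T3} there are $\lap1$ friezes for each choice of the $b_i$. Let $e$ be the greatest common divisor of the entries of a frieze. The vectors span a lattice of index $e$, and are determined by the frieze up to $SL_2(\Q)$. They therefore fall into at most $\sum_{d\mid e}d\lap e$ orbits under $SL_2(\Z)$. Each orbit contains $\lap1$ walks, because a matrix taking one edge to another has entries $\lap\sqrt{MN}/Y\ll1$. By \eqref{H1}, the number of these walks is
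\[\lap\sum_{e\le CY}e\Big(\frac B{\min(pe,Y^{1/C})}\Big)^{2r}\ll(B/P)^{2r},\]
provided that $\delta\le1/(2C)$ and $r\ge2C$.

Walks with a repeated vertex are handled by a known argument (compare Janzer \cite{Jan}). The numbers $(A^{2s})_{xx}$ are moments of a positive measure, and so are log-convex in $s$. If $D$ is the maximal degree, the number of such walks is therefore
\[\ll\max_{0<s<r}\sum_x(A^{2s})_{xx}(A^{2r-2s})_{xx}\le Dt_{r-1}\le DX^{1/r}t_r^{1-1/r},\]
since there are at most $X$ vertices. Thus $t_r\lap(B/P)^{2r}+D^rX$. For $\delta\le\eta$ we have
\[D\lap(B/P)\sqrt{M/N}\lap(B/P)^2X^{-\eta/2},\]
and the lemma follows if $r\ge2/\eta$.
\end{proof}

Insert the singular value decomposition of $K_p$ in \eqref{copies}. Since a primitive vector lies in only one lattice of index $p$, we have $\sum_g\|\beta\circ g\|^2\lap N$ and $\sum_g\|\alpha\circ g\|^2\lap M$. So the singular values below $B/(PR)$ contribute $\lap YB/(PR)$. By Lemma \ref{L5} there are $\lap1$ others, each $\lap B/P$. Cauchy's inequality now shows that for each $p\in\mathcal P$ there is a unit vector $\psi_p$ with
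\begin{equation}\label{profile}
\sum_{g\in\mathcal G_p}|\av{\beta\circ g,\psi_p}|^2\gap N.
\end{equation}

\section{Proof of Proposition \ref{P4}; combining several primes}\label{S7}

We show that \eqref{profile} is impossible for uniform $\beta$. First we need the case of dense sets of determinants.

\begin{lem}\label{L6}
For each $c>0$ there is $c_1>0$ such that, if $\beta$ is $c$-uniform, $|\lambda|\le1$ and $\lambda(0)=0$, then
\[\sum_{|w|^2\le2N}\Big|\sum_z\beta(z)\lambda(\det(z,w))\Big|\ll N^{2-c_1}.\]
\end{lem}
\begin{proof}
We use Theorem 2 of Heath-Brown and Li \cite{HBL}. For bounded $\gamma_1,\gamma_2$ supported on $[1,V]$, with $V,D_0\le X$, it gives
\begin{equation}\label{BDH}
\sum_{D\le D_0}\ \sum_{\substack{r\modd D\\(r,D)=1}}\Big|\frac1{\phi(D)}\sum_{\substack{\chi\modd D\\ \operatorname{cond}\chi>Q_0}}\bar\chi(r)\sum_{n_1,n_2}\gamma_1(n_1)\gamma_2(n_2)\chi(n_1)\bar\chi(n_2)\Big|^2\lap\Big(D_0+\frac{V^2}{Q_0}\Big)V^2.
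\end{equation}
We may assume that $\lambda$ is supported on $[1,3N]$. Let $E$ be a small power of $N$, and let $W\ge0$ be smooth and compactly supported, with $W(x)\ge1$ for $|x|^2\le2$. It suffices to show that
\[\sum_wW(w/\sqrt N)\Big|\sum_z\beta(z)\lambda(\det(z,w))\Big|^2\lap N^3/E.\]
Expand the square and put $\Delta=\det(z_1,z_2)$. The pairs with $\Delta\ll N/E$ contribute $\lap N^3/E$. For the others, $z_1\equiv rz_2\modd\Delta$ with $(r,\Delta)=1$. The map $w\mapsto(m_1,m_2)$, where $m_i=\det(z_i,w)$, is a bijection from $\Z^2$ to the lattice $m_1\equiv rm_2\modd\Delta$. Its inverse is $w=(m_1z_2-m_2z_1)/\Delta$.

As a function of the $z_i/\sqrt N$ and $m_i/N$, the weight $W$ has derivatives $O(E^2)$. We may thus split these variables into $O(E^{18})$ boxes of side $E^{-3}$, on which $|\Delta|\ge N/E$, and replace $W$ by a constant on each. It remains to show that, on each box,
\begin{equation}\label{box}
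\sum_{z_1,z_2}\beta(z_1)\bar\beta(z_2)\sum_{m_1\equiv rm_2\modd\Delta}\lambda(m_1)\bar\lambda(m_2)\lap N^3E^{-19}.
\end{equation}

Sort the terms by $e=(m_1,\Delta)=(m_2,\Delta)$. Put $m_i=en_i$ and $D=|\Delta|/e$, and detect $n_1\equiv rn_2\modd D$ by characters. Two pairs $(z_1,z_2)$ with the same $\Delta$ and the same $r\modd\Delta$ differ by an element of $SL_2(\Z)$ with entries $O(E)$. So each pair $(D,r\bmod D)$ arises $O(eE^4)$ times. By Cauchy's inequality and \eqref{BDH}, the characters of conductor greater than $Q_0=E^{46}$ contribute
\[\lap\sum_{e\le2N}eE^4\,\frac{N^2}{e^2}\Big(\frac Ne+\frac{N^2}{e^2Q_0}\Big)^{1/2}\lap N^3E^{-19}.\]

For the other characters we pass to the primitive character $\chi\modd h$, and detect $(n_i,D)=1$ by M\"obius inversion over $d_i\mid(n_i,D)$. We also write $D/\phi(D)=\sum_{d_0\mid D}\mu^2(d_0)/\phi(d_0)$. Their contribution to the inner sum of \eqref{box} becomes
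\[\frac{N^2}{|\Delta|}\sum_{h\le Q_0}\sum_\chi\sum_{e,d_0,d_1,d_2}\frac{\kappa(\chi,e,d_0,d_1,d_2)}{e\,\phi(d_0)d_1d_2}\,1_{e[h,d_0,d_1,d_2]\mid\Delta}\ \bar\chi(r),\]
where $\kappa\ll1$ is independent of $z_1,z_2$. By the divisor bound, the terms with $ed_0d_1d_2>E^{120}$ contribute $\lap N^3E^{-27}$ to \eqref{box}. There are $E^{O(1)}$ other terms. For fixed $z_2$, each is $1/|\Delta|$ times a function of $z_1$ with period $E^{O(1)}$. By \eqref{unif} and partial summation they contribute $\lap E^{O(1)}N^{3-c}$. This proves \eqref{box} if $E$ is a small enough power of $N$.
\end{proof}

Return to \eqref{profile}, and put $c_g=N^{-1/2}\overline{\av{\beta\circ g,\psi_p}}$, so that $c_g\lap P^{-1/2}$. For square-summable $F$ supported on primitive vectors, define
\[T_pF(u)=\sum_{g\in\mathcal G_p}c_gF(gu).\]
Then $\|T_p\|\lap1$ by Cauchy's inequality. On the other hand \eqref{profile} gives $\av{T_p\beta,\psi_p}\gap N^{1/2}$. So the positive operator $\Sigma=(\#\mathcal P)^{-1}\sum_pT_p^*T_p$ satisfies $\av{\Sigma\beta,\beta}\gap N$.

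Choose $j=O_\delta(1)$ so that $U=P^j$ and $L=N/U$ satisfy $P\le L<P^2$. As $\|\beta\|^2\lap N$, Jensen's inequality gives $\av{\Sigma^j\beta,\beta}\gap N$. Expand $\Sigma^j$ as a sum over $p_1,\dots,p_j$. Tuples with a repeated prime contribute $\lap N/P$. For distinct primes, the term indexed by $g_i,g_i'\in\mathcal G_{p_i}$ has a coefficient $\lap U^{-2}$, multiplied by
\begin{equation}\label{word}
\sum_{z\in\Gamma}\bar\beta(z)\beta(\gamma z),\qquad\gamma=g_j'g_j^{-1}\cdots g_1'g_1^{-1}.
\end{equation}
Here $\Gamma$ is the set of $z$ which stay integral as the factors of $\gamma$ are applied in turn. Since $g_i'g_i^{-1}\in SL_2(\Z_\ell)$ for all primes $\ell\ne p_i$, it is a lattice of index $q=p_1\cdots p_j$. For the same reason, the intermediate vectors are primitive whenever $z$ and $\gamma z$ are. Note also that $\|\gamma\|\lap1$.

Fix the ordered primes. The lattice $\Gamma$ determines $g_1$, and then $\Gamma$ and $g_1'$ determine $g_2$, and so on. Thus each $\Gamma$ occurs in $O(U)$ terms. It contains $O(L)$ primitive vectors of $\Omega_N$. Only $O(U/R^2)$ lattices of index $q$ have a non-zero vector shorter than $\sqrt U/R$. Summed over the primes, these contribute $\lap N/R^2$, and we discard them.

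Moreover $\gamma g_1\in SL_2(\Z_{p_1})g_1'$. So $\Gamma$ and $\gamma$ determine $g_1'$ up to left multiplication by an element of $SL_2(\Z)$, whose entries must be $\lap1$. Continuing in this way, we see that each pair $(\Gamma,\gamma)$ occurs $\lap1$ times.

Let $\mathcal H_q$ be the set of integer matrices with determinant $q$ and entries at most $R\sqrt U$, so that $\#\mathcal H_q\lap U$. For suitable $R=X^{o(1)}$ we may write $\Gamma=G\Z^2$ and $\gamma G=G'$ in \eqref{word}, with $G,G'\in\mathcal H_q$. We conclude that
\[\sum_{q\asymp U}\ \sum_{G,G'\in\mathcal H_q}\Big|\sum_u\bar\beta(Gu)\beta(G'u)\Big|\gap NU^2=LU^3.\]
Apply Cauchy's inequality, expand the square and change the order of summation. This gives
\[\sum_{u,u'}\ \sum_{q\asymp U}\Big|\sum_{G\in\mathcal H_q}\beta(Gu)\bar\beta(Gu')\Big|^2\gap L^2U^3,\]
where $u,u'$ are primitive and $|u|^2,|u'|^2\lap L$. The terms $u'=\pm u$ contribute $\lap LU^3$. Hence there are independent $u,u'$, and coefficients $|\lambda_q|\le1$, such that
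\[\Big|\sum_q\lambda_q\sum_{G\in\mathcal H_q}\beta(Gu)\bar\beta(Gu')\Big|\gap U^2=N^2L^{-2}.\]

Put $z=Gu$ and $w=Gu'$, so that $\det(z,w)=q\det(u,u')$. Integrality of $G$ is a congruence condition on $(z,w)$ modulo $\det(u,u')\lap L$, and the bound on its entries is a convex condition. Split $z$ and $w$ into residue classes and into squares of side $\sqrt N/L^3$. The pairs of squares meeting the boundary of the convex region contribute $\lap N^2L^{-3}$. Lemma \ref{L6} applies to each of the $\lap L^{16}$ other pieces, and gives $N^2L^{-2}\lap L^{16}N^{2-c_1}$. But $L\le X^{\delta}$ and $N\gg X^{1/3}$, while $c_1$ depends only on $c$. For small $\delta$ this is a contradiction, and Proposition \ref{P4} follows.

\section{Counting friezes}\label{S8}

It remains to prove Theorem \ref{T3}. We abbreviate ``simple normal crossings'' to snc, and use the following two results.

\smallskip\noindent\textbf{Vojta's inequality} (\cite[Conjectures 2.1 and 2.3]{Voj}, \cite{OAI}). \emph{Let $W$ be a smooth projective variety over a number field, $D$ a reduced snc divisor and $A$ a big divisor. Let $\epsilon>0$ and $s\ge1$. Outside a proper closed subset, all algebraic points $x$ of degree at most $s$ satisfy}
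\[h_{K_W+D}(x)\le N(D,x)+d(x)+\epsilon h_A(x)+O(1).\]
Here $N(D,x)$ is the contribution of the finite places to the logarithmic height $h_D(x)$, and $d(x)$ is the normalized logarithmic discriminant of the field of $x$. We do not need the stronger truncated form.

\smallskip\noindent\textbf{Positivity} (Campana and P\u aun \cite[Theorem 3.4]{CP}; see also \cite[Proposition 4.1]{Dru}). \emph{Let $\varphi:W\to T$ be a flat surjective morphism with connected fibres between smooth complex projective varieties. Let $D$ be a reduced snc divisor whose components dominate $T$. If $K_W+D$ is pseudo-effective on the geometric generic fibre, then
\[K_{W/T}+D-\sum_\Xi\big(\varphi^*\Xi-(\varphi^*\Xi)_{\rm red}\big)\]
is pseudo-effective, where $\Xi$ runs over the prime divisors of $T$.}

\subsection{Families of friezes with constant sides}
The first lemma is a degree argument of the kind behind Nagao's theorem on $SL_2$ of a polynomial ring.

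\begin{lem}\label{L7}
Let $\mathcal O\supset\mathbb C$ be an integral domain with a valuation $-\deg$, trivial on $\mathbb C$, such that non-constant elements have positive degree. A frieze over $\mathcal O$ with constant sides is constant.
\end{lem}
\begin{proof}
We use induction on the order $n$, the case $n\le3$ being trivial. Suppose that $\Delta_{ij}$ has maximal degree, and that this degree is positive. The relation
\[\Delta_{i-1,i+1}\Delta_{ij}=\Delta_{i-1,i}\Delta_{i+1,j}+\Delta_{i,i+1}\Delta_{i-1,j}\]
shows that $\Delta_{i-1,i+1}$ is a non-zero constant. Deleting the index $i$ therefore leaves a frieze with constant sides, which is constant by induction. The same relation now shows that $\Delta_{ij}$ is constant, a contradiction.
\end{proof}

\begin{lem}\label{L8}
Let $W$ be a smooth complex projective variety of positive dimension, and $D$ a reduced snc divisor. Let $(\Delta_{ij})$ be a frieze of rational functions, regular outside $D$ and with constant sides, which defines a generically finite map. Then $K_W+D$ is pseudo-effective.
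\end{lem}
\begin{proof}
Take a counterexample of least dimension. For a small ample $\Q$-divisor $A$, the divisor $K_W+D+A$ is not pseudo-effective, and $D+A$ is $\Q$-linearly equivalent to a klt boundary. By \cite[Corollary 1.3.3]{BCHM} there are a birational contraction $W\dashrightarrow W'$ and a Mori fibration $W'\to Z$, with $W'$ $\Q$-factorial and klt. If $D'$ is the push-forward of $D$, then $-(K_{W'}+D')$ is relatively ample, since the push-forward of $A$ is relatively nef. The $\Delta_{ij}$ are regular outside $D'$.

Replace $W$ by a log resolution of $(W',D')$, and $D$ by the strict transform of $D'$ plus all exceptional divisors. The hypotheses still hold. If $\dim Z>0$, then on a general fibre of $W\to Z$ the divisor $K_W+D$ has anti-ample push-forward. That fibre is a smaller counterexample. So $Z$ is a point, $W'$ is a Fano variety of Picard number one, and $K_W+D$ is still not pseudo-effective.

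If $D'$ has at most one component, then the frieze is constant, by Lemma \ref{L7} with $\deg$ the order of the pole along $D'$. This is impossible. So $D'$ has two components at least, and hence $\dim W\ge2$. Suitable multiples of these components are linearly equivalent. Thus there is a non-constant function with no zeros or poles outside $D$.

After blowing up inside $D$, this function gives a morphism to $\mathbb P^1$. Let $\varphi:W\to T$ be its Stein factorization, and let $D_T$ be the reduced preimage of $\{0,\infty\}$ in the curve $T$. Then $\deg(K_T+D_T)\ge0$, and $D$ contains $\varphi^{-1}(D_T)$. By minimality, $K_W+D$ is pseudo-effective on the general fibres. Apply the positivity theorem to the horizontal part of $D$, and add $\varphi^*(K_T+D_T)$. The result is a pseudo-effective divisor not exceeding $K_W+D$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{T3}}
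We obtain uniformity from fibre powers, as Caporaso, Harris and Mazur \cite{CHM} did. We also group points modulo an auxiliary prime, as in Heath-Brown's determinant method \cite{HBD}.

Regard friezes as points of $\mathbb A^m$, where $m=\binom n2$. If the theorem fails, there are $\epsilon>0$, a sequence $H\to\infty$, and sets $S_H$ of at least $H^\epsilon$ friezes with common sides and integer entries at most $H$. Consider all such data, for all $\epsilon>0$, together with geometrically irreducible varieties $V_H\supset S_H$ of bounded degree and fixed dimension $d$. Choose them with $d$ minimal. Then $d\ge1$, and
\begin{equation}\label{dense}
\text{a proper closed subset of $V_H$ of bounded degree contains at most $H^{o(1)}$ points of $S_H$.}
\end{equation}

In particular, for large $H$, a polynomial of bounded degree vanishing on $S_H$ vanishes on $V_H$. So the generic point of $V_H$ is a frieze with constant sides. Also, for some fixed $e$, the variety $V_H$ is cut out by the space of polynomials of degree at most $e$ vanishing on $S_H$. By Cramer's rule this space is a rational point, of logarithmic height $O(\log H)$, on a Grassmannian. Passing to a subsequence, we may suppose that these points lie in an irreducible variety $T_0$ and eventually leave each of its proper closed subsets. The closures of the $V_H$ are then fibres of an irreducible family $\mathcal V\subset\mathbb P^m\times T_0$, whose generic fibre is geometrically irreducible and has constant sides.

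We apply semistable reduction \cite{AK,ALT}. Over some number field, it provides an alteration $T\to T_0$ and a modification $W$ of the main component of $\mathcal V\times_{T_0}T$, with the following properties. Both $W$ and $T$ are smooth and projective. The morphism $\varphi:W\to T$ is given in local coordinates by $t_i=\prod_{l\in J_i}x_l$, with disjoint non-empty sets $J_i$. The reduced horizontal part $D$ of the preimage of the hyperplane at infinity is defined by a product of some of the remaining coordinates. By Lemma \ref{L8} and the positivity theorem, $K_{W/T}+D$ is pseudo-effective.

Lift the point of $T_0$ to a point $t\in T$ of bounded degree. Its height is $O(\log H)$, and hence
\begin{equation}\label{base}
|h_{K_T}(t)|+d(t)\le C_1\log H
\end{equation}
for a constant $C_1$. Put $\kappa=\epsilon/(2m)$. Let $W^\circ\subset W\setminus D$ be a dense open set on which $\varphi$ is smooth and the modification is an isomorphism. By \eqref{dense}, all but $H^{o(1)}$ points of $S_H$ lift to points $x\in W^\circ$ over $t$, defined over the field of $t$. On shrinking $W^\circ$ we may suppose that they have height $O(\log H)$. Since $K_{W/T}+D$ plus any ample $\Q$-divisor is big, we may also suppose that
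\begin{equation}\label{lower}
h_{K_{W/T}+D}(x)\ge-\tfrac12\kappa\log H.
\end{equation}
Since friezes in $S_H$ have integer entries, $N(D,x)=O(1)$.

Fix integral models. By the height bound, for each $x$ there are $O(1)$ rational primes $p\ge H^\kappa$ above which $x$ has a reduction outside $W^\circ$. So some prime $p\in[H^\kappa,2H^\kappa]$ has no such bad reduction for at least half of the points. Among these, $\gg H^{\epsilon/2}$ come from a single class of $\Z^m$ modulo $p$. Call this set $S'$. Its points have the same reduction in $W^\circ$ at each prime above $p$.

Let $j$ be a large fixed integer, let $W_j$ be the $j$-fold fibre power of $W$ over $T$, and put $D_j=\sum\mathrm{pr}_i^*D$. The variety $W_j$ is irreducible. Locally it is the product of a normal toric complete intersection and an affine space, and $D_j$ is a union of coordinate hyperplanes in the latter. Gorenstein toric singularities are canonical. Hence $W_j$ is canonical, the pair $(W_j,D_j)$ is log canonical, and
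\[K_{W_j}+D_j=\sum_{i=1}^j\mathrm{pr}_i^*(K_{W/T}+D)+K_T,\]
where $K_T$ is pulled back to $W_j$.

Take a log resolution $\mu:\tilde W\to W_j$ which, over the fibre power of $W^\circ$, is the blow-up of the diagonal. Let $E$ be the closure of the exceptional divisor of that blow-up, and let $\tilde D$ be the reduced preimage of $D_j$. The diagonal has codimension $(j-1)d$, so
\begin{equation}\label{disc}
K_{\tilde W}+\tilde D=\mu^*(K_{W_j}+D_j)+\big((j-1)d-1\big)E+E'
\end{equation}
with $E'$ effective.

Let $\mathbf x\in\tilde W$ lie over a tuple $(x_1,\dots,x_j)$ of distinct points of $S'$. Then $N(\tilde D,\mathbf x)=O_j(1)$ and $d(\mathbf x)=d(t)$. The point $\mathbf x$ lies on neither $E$ nor $E'$, but reduces into $E$ at every prime above $p$. Thus $h_E(\mathbf x)\ge\kappa\log H-O_j(1)$. By \eqref{dense} we may choose $x_1,\dots,x_j$ successively so that $\mathbf x$ avoids any given proper closed subset of $\tilde W$, once $H$ is large.

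Now apply Vojta's inequality to $(\tilde W,\tilde D)$. We take $A$ to be the pull-back of an ample divisor on $W_j$, and take its coefficient so small that this term is at most $\log H$. Together with \eqref{base}, \eqref{lower} and \eqref{disc}, this gives
\[(j-2)\kappa\log H-\tfrac12j\kappa\log H\le(C_1+1)\log H+O_j(1).\]
Since $C_1$ and $\kappa$ do not depend on $j$, this is false when $j$, and then $H$, is large. This proves Theorem \ref{T3}, and completes the proofs of Theorems \ref{T1} and \ref{T2}.

\end{document}
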